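\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Lorentz Gas in Hyperbolic Spaces and Ballistic Motion up to the Percolation Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the random Lorentz gas, a point particle is reflected by fixed, possibly overlapping balls whose centres form a Poisson process. In Euclidean space the particle is expected to diffuse at every density for which the vacant set percolates, but the classical limit theorems require the obstacles to become dilute. The same restriction applies to what is known in the hyperbolic plane.

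We treat the model at fixed density in the hyperbolic space $\mathbb{H}^d$, for every $d\ge2$, every radius and every intensity. We prove that almost every trajectory in an unbounded vacant component escapes to infinity at a positive deterministic speed. The localization transition is therefore exactly the percolation transition of the vacant set, and no recurrent or sub-ballistic phase precedes it. We also prove that the environment seen from the particle is ergodic on the union of the unbounded components.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Write $M\triangleq\mathbb{H}^d$ for the hyperbolic space of dimension $d\ge2$ and curvature $-1$, with distance $\rho$, base point $o$ and ideal boundary $\partial M$. Fix $r,\lambda>0$ and let $\omega$ be a Poisson process on $M$ with intensity $\lambda\cdot\mathrm{vol}$ and law $\bP$. Each $y\in\omega$ is the centre of a closed ball $O_y$ of radius $r$, with boundary $S_y$. The \emph{vacant set} is
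\[
D=D(\omega)\triangleq M\setminus\bigcup_{y\in\omega}O_y .
\]
A particle follows geodesics in $D$ at unit speed and is reflected specularly by the obstacles $O_y$. We denote by $\Phi_tz=(X_t,V_t)$ its position and velocity at time $t$ when it starts from $z\in T^1D$. The flow $\Phi_t$ is defined almost everywhere and preserves the Liouville measure $\mu$.

Let $p_\infty(\lambda)$ be the probability that $o$ lies in an unbounded component of $D$, and set $\lambda_c\triangleq\sup\{\lambda:p_\infty(\lambda)>0\}$. The usual comparison with finitely dependent percolation gives $0<\lambda_c<\infty$. For $\lambda>\lambda_c$ every particle is trapped. Our question is what happens when the geometry leaves room for escape.

In Euclidean space, the following picture is conjectured and is supported by simulations (see, e.g., \cite{HFF06}):
\begin{itemize}
\item[\bf E-(i)] Transport ceases exactly at the percolation threshold of the vacant set.
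\item[\bf E-(ii)] Below this threshold, a particle in the unbounded component spreads at the same rate as a Brownian motion.
\end{itemize}
Gallavotti \cite{Ga69}, Spohn \cite{Sp78} and Boldrighini--Bunimovich--Sinai \cite{BBS83} obtained a Markovian random flight in the Boltzmann--Grad limit, where $r\to0$ with $\lambda r^{d-1}$ fixed. In dimension three, Lutsko and T\'oth \cite{LT20} proved diffusive behavior in this limit for times $o((r|\log r|)^{-2})$. At fixed density, diffusion is known for periodic disjoint obstacles with finite horizon: see \cite{BS81} for $d=2$ and \cite{CCL26} for balls in $d=3$. For aperiodic planar configurations with uniform geometry, recurrence implies ergodicity \cite{Len03} and the K-property \cite{CL26}. The difficulties of the non-periodic problem are discussed in \cite[Section 5.6.3]{DL26}.

The hyperbolic model was studied by Orsingher, Ricciuti and Sisti \cite{ORS16}, who established its Boltzmann--Grad limit in $\mathbb{H}^2$ at fixed times. Benjamini, Jonasson, Schramm and Tykesson \cite{BJST09} showed that in $\mathbb{H}^2$ the vacant set contains entire geodesics when $\lambda$ is small, but these form a $\mu$-null set. We know of no earlier result on the large-time behavior of typical trajectories in $\mathbb{H}^d$ for any fixed $r$ and $\lambda$.

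The random flight suggests what to expect. It is generated by a product of independent random isometries, so it escapes linearly by Furstenberg's theorem \cite{Fu63}, as does hyperbolic Brownian motion. The analogue of {\bf E-(ii)} is therefore ballistic motion. At fixed density, however, the particle meets the same obstacles many times, and near $\lambda_c$ it moves through a maze of pockets and narrow necks. Stationarity and negative curvature alone do not force a positive speed: a particle on a horocycle escapes only logarithmically. Our main result shows that the hyperbolic versions of {\bf E-(i)} and {\bf E-(ii)} nevertheless hold at all densities.

\begin{thm}\label{thm:speed}
Let $d\ge2$ and $r,\lambda>0$, and suppose that $p_\infty(\lambda)>0$. There is a constant $\ell=\ell(d,r,\lambda)\in(0,1)$ with the following property. For $\bP$-a.e.\ $\omega$ and $\mu$-a.e.\ $z$ based in an unbounded component of $D(\omega)$,
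\[
\lim_{t\to\infty}\frac{\rho(X_0,X_t)}{t}=\ell,
\]
and $X_t$ converges to a point of $\partial M$.
\end{thm}

By isometry invariance, a particle launched from $o$ thus escapes at speed $\ell$ with probability exactly $p_\infty(\lambda)$. Otherwise $o$ is covered or lies in a bounded component. Our second result identifies the time averages along the trajectory.

\begin{thm}\label{thm:erg}
Let $d\ge2$ and $r,\lambda>0$.
\begin{itemize}
\item[(a)] Almost surely, the billiard flow in each bounded component of $D$ is ergodic.
\item[(b)] Suppose that $p_\infty(\lambda)>0$. Let $f(\omega,z)$ be bounded, measurable and invariant under the diagonal action of the isometries of $M$, and let $z_o$ be a unit vector at $o$. For $\bP$-a.e.\ $\omega$ and $\mu$-a.e.\ $z$ based in an unbounded component,
\[
\lim_{t\to\infty}\frac1t\int_0^tf(\omega,\Phi_sz)\,ds=\bE\big[f(\omega,z_o)\,\big|\,o\text{ lies in an unbounded component}\big].
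\]
\end{itemize}
\end{thm}

In hyperbolic space the vacant set can have infinitely many unbounded components \cite{Ty07}. Part (b) says that the particle records the same statistics in all of them. It is a dynamical counterpart of the indistinguishability theorem of Mu and Sapozhnikov \cite{MS25}.

The proof that $\ell>0$ is by contradiction. If the speed vanishes, a theorem of Ledrappier \cite{Le86} produces a probability measure on $\partial M$ which is determined by the obstacles hit in the future, and also by those hit in the past. Such two-sided use of his theorem goes back to \cite{BGV03}. We show that any quantity with this property is constant on each vacant component. The component would then select a measure on $\partial M$, which we exclude by mass transport.

Most of the work lies in the middle step, a local ergodic theorem. The classical theorems of this kind \cite{Si70,SC87,KSS89,BCST02} concern compact tables. Our table is infinite and curved, and it has corners, arbitrarily narrow necks and unbounded free flights. We keep the strategy of Sinai and Chernov, in which one shows that short stable and unstable leaves are too rare to separate two invariant sets; separating hypersurfaces were also studied in \cite{CS07}. We obtain the bound on short leaves by averaging over $\omega$, and we conclude through the structure theorem for sets of finite perimeter. No bound on the complexity of the singularities is needed.

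\begin{rem}
The argument gives no explicit lower bound on $\ell$, and we do not address the fluctuations of $\rho(X_0,X_t)$.
\end{rem}

\section{Positive speed and ergodicity}

This section derives both theorems from two key lemmas, which are proved in Sections \ref{sec:local} and \ref{sec:boundary}. We always assume that $\omega$ is locally finite and that no two spheres $S_y$ are tangent, as is the case almost surely. Open balls are denoted by $B(x,R)$.

\subsection{Some basic facts about trajectories}

A \emph{corner} is a point lying on two of the spheres. A trajectory is \emph{regular} on a time interval if it meets no corner, meets the spheres only transversally, and has finitely many collisions in each compact subinterval. At a collision, $N$ denotes the outer unit normal of the obstacle and $\varphi\in[0,\pi/2)$ its angle with the outgoing velocity.

Let $p_0,\dots,p_n$ be the successive vertices of a piece of regular trajectory. The function $L(q_0,\dots,q_n)\triangleq\sum_k\rho(q_{k-1},q_k)$ is convex on $M^{n+1}$, and the law of reflection reads
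\begin{equation}\label{eq:grad}
\nabla_{q_k}L(p_0,\dots,p_n)=-2\cos\varphi_k\,N_k,\qquad0<k<n.
\end{equation}
Since obstacles are convex, the trajectory is therefore a shortest path between its endpoints among those visiting the same obstacles in the same order. This observation and its use in the next lemma are due to \cite{BFK98}.

\begin{lem}\label{lem:acc}
A trajectory which is regular on $[0,t_*)$, with $t_*<\infty$, has finitely many collisions in $[0,t_*)$.
\end{lem}

\begin{proof}
Let $p\triangleq\lim_{t\uparrow t_*}X_t$. If $s$ is close to $t_*$, all obstacles hit after time $s$ contain $p$. By minimality, $t-s\le\rho(X_s,p)+\rho(p,X_t)$ for $s<t<t_*$. Letting $t\uparrow t_*$ shows that $X$ is a geodesic on $[s,t_*)$.
\end{proof}

A trajectory can thus cease to be regular only at a corner or a tangency, after finitely many collisions. By Lemma \ref{lem:sing} below, whose proof is purely geometric, this happens on a $\mu$-null set. Moreover, a given geodesic ray almost surely meets an obstacle. Hence, almost surely, $\mu$-a.e.\ trajectory is regular on $\mathbb{R}$ and has infinitely many collisions in both time directions. We write
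\[
\cdots<t_{-1}<t_0\le0<t_1<\cdots
\]
for its collision times, $p_k\triangleq X_{t_k}$ for the collision points and $y_k\in\omega$ for the corresponding centres. The sequence $(y_k)_{k\in\mathbb{Z}}$ is the \emph{itinerary}.

\subsection{The stationary representation}

We represent a collision by its outgoing unit vector. The collision map $T$ preserves the measure $\mu_\partial\triangleq\cos\varphi\,dp\,dv$, and $\Phi_t$ is the suspension of $T$ under the free flight time $\tau$.

Fix a torsion-free cocompact lattice $\Gamma\subset\mathrm{SO}^+(d,1)$, which exists by \cite{Bo63}, and a bounded Borel fundamental domain $\Pi\ni o$. Set
\[
Y\triangleq\{\zeta=(\omega,z):z\text{ is a collision with }y_0(z)\in\Pi\}.
\]
The measure $\bP(d\omega)\mu_\partial(dz)$ is finite on $Y$, and we normalize it to a probability $\mathbf{Q}$. Let $\gamma_n(\zeta)\in\Gamma$ be given by $y_n\in\gamma_n\Pi$, and define
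\[
\hat T(\omega,z)\triangleq(\gamma_1^{-1}\omega,\gamma_1^{-1}Tz).
\]
The integral of a $\Gamma$-invariant function is the same over all fundamental domains, and $T$ and $\Phi_t$ carry fundamental domains to fundamental domains. Consequently $\hat T$ is an invertible map preserving $\mathbf{Q}$, and for all $\Gamma$-invariant $f\ge0$ and $t\in\mathbb{R}$,
\begin{align}
\bE\int_{\{y_0\in\Pi\}}\int_0^\tau f(\omega,\Phi_sz)\,ds\,\mu_\partial(dz)
&=\bE\int_{T^1(D\cap\Pi)}f(\omega,z)\,\mu(dz)\nonumber\\
&=\bE\int_{T^1(D\cap\Pi)}f(\omega,\Phi_tz)\,\mu(dz).\label{eq:stat}
\end{align}
In particular $\tau\in L^1(\mathbf{Q})$. By the theorems of Birkhoff and Kingman, the limits
\begin{equation}\label{eq:limits}
\lim_{n\to\pm\infty}\frac{t_n}{n}\in(0,\infty),\qquad
\mathsf{s}(\zeta)\triangleq\lim_{n\to\infty}\frac{\rho(p_0,p_n)}{n}
\end{equation}
exist almost everywhere and are $\hat T$-invariant.

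\begin{lem}\label{lem:code}
Up to $\mathbf{Q}$-null sets, $\omega$ and the itinerary generate the $\sigma$-algebra of $Y$.
\end{lem}

\begin{proof}
Take two regular trajectories with the same itinerary and with collision points $p_k,p_k'$. Let $q_k(u)$, $u\in[0,1]$, be the geodesic from $p_k$ to $p_k'$, and put
\[
\eta_k\triangleq-2\cos\varphi_k\langle N_k,\dot q_k(0)\rangle .
\]
Then $\eta_k\ge0$, with equality only if $p_k=p'_k$. The function $l(u)\triangleq L(q_{-n}(u),\dots,q_n(u))$ is convex. Each of the two endpoints contributes at most $2r$ to $|l'|$, so \eqref{eq:grad} gives
\[
\sum_{|k|<n}\eta_k-4r\le l'(0)\le l'(1)\le4r .
\]
Now sample the two trajectories from $\mathbf{Q}$, conditionally independently given $\omega$ and the itinerary. The sequence $(\eta_k)$ is then stationary, nonnegative and summable. It therefore vanishes, and the trajectories coincide almost surely.
\end{proof}

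\subsection{Reduction to two key lemmas}

The first key lemma says that a quantity which can be read off from each half of the itinerary depends only on the component.

\begin{lem}\label{lem:key1}
For $\bP$-a.e.\ $\omega$ the following holds. If $f^-,f^+$ are real Borel functions on $\omega^{\mathbb{N}}$ such that
\[
f^-(y_0,y_{-1},\dots)=f^+(y_1,y_2,\dots)\qquad\mu\text{-a.e.\ on }T^1D,
\]
then their common value is a.e.\ constant on $T^1\cC$ for each component $\cC$ of $D$.
\end{lem}

The second does not involve the dynamics.

\begin{lem}\label{lem:key2}
Suppose that a family $\mathfrak{C}(\omega)$ of unbounded components of $D(\omega)$, and a probability measure $\fm_\cC$ on $\partial M$ for each $\cC\in\mathfrak{C}(\omega)$, are chosen in a measurable and $\Gamma$-equivariant way. Then $\mathfrak{C}=\emptyset$ almost surely.
\end{lem}

We assume both lemmas for the rest of this section. Functions on $Y$ are extended to all collisions by $\Gamma$-invariance. A collision is said to belong to the component containing its outgoing flight.

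\begin{lem}\label{lem:hopf}
Let $f$ be a $\hat T$-invariant function on $Y$. Almost surely, $f$ is a.e.\ constant on the collisions of each component.
\end{lem}

\begin{proof}
We may take $f$ bounded. By Lemma \ref{lem:code}, it suffices to treat the Birkhoff limit of a bounded function $g(\omega,y_{-k},\dots,y_k)$. This limit can be computed from the terms $g\circ\hat T^n$ with $n>k$, and also from those with $n\le-k$. For fixed $\omega$ it is therefore a function of each half of the itinerary, and Lemma \ref{lem:key1} applies.
\end{proof}

We also need the following published result.

\begin{thm}[Ledrappier \cite{Le86}; see also {\cite[Theorem 7.2]{Vi14}}]\label{thm:led}
Let $\mathsf{T}$ be a measure-preserving map, not necessarily invertible, of a standard probability space $(Z,P)$. Let $G:Z\to\mathrm{GL}(k,\mathbb{R})$ be measurable with $\log\|G^{\pm1}\|\in L^1(P)$. Suppose that the largest and smallest Lyapunov exponents of $G$ agree almost everywhere. If a probability measure $P(d\zeta)\fm_\zeta(d\xi)$ on $Z\times\mathbb{P}(\mathbb{R}^k)$ is invariant under $(\zeta,\xi)\mapsto(\mathsf{T}\zeta,G(\zeta)\xi)$, then $\fm_{\mathsf{T}\zeta}=G(\zeta)_*\fm_\zeta$ for $P$-a.e.\ $\zeta$.
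\end{thm}

Let $Y_\infty\subseteq Y$ be the invariant set of collisions in unbounded components.

\begin{prop}\label{prop:pos}
One has $\mathsf{s}>0$ almost everywhere on $Y_\infty$.
\end{prop}

\begin{proof}
Suppose that $Y_0\triangleq Y_\infty\cap\{\mathsf{s}=0\}$ has positive measure. By Lemma \ref{lem:hopf}, it corresponds to an equivariant family $\mathfrak{C}(\omega)$ of unbounded components. The proof of that lemma also shows that $Y_0$ belongs, up to null sets, to both
\[
\cF^+\triangleq\sigma(\omega,y_k:k\ge0)\quad\text{and}\quad\cF^-\triangleq\sigma(\omega,y_k:k\le0).
\]
We condition $\mathbf{Q}$ on $Y_0$ and consider the cocycle $G\triangleq\gamma_1^{-1}$, whose $n$-step product is $\gamma_n^{-1}$. Since
\[
\log\|\gamma_n^{\pm1}\|=\rho(o,\gamma_no)=\rho(p_0,p_n)+O(1),
\]
it is integrable and all its Lyapunov exponents vanish.

Identify $\partial M$ with the projectivized light cone in $\mathbb{P}(\mathbb{R}^{d+1})$. The probability measures on $Y_0\times\partial M$ with first marginal $\mathbf{Q}$ form a convex set, which is weak$^*$ compact in the dual of $L^1(Y_0;C(\partial M))$. The skew product acts on it continuously and affinely, so it has a fixed point $\mathbf{Q}(d\zeta)\fm_\zeta(d\xi)$. As $\hat T$ is invertible,
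\begin{equation}\label{eq:equiv}
\fm_{\hat T\zeta}=G(\zeta)_*\fm_\zeta .
\end{equation}

The cocycle is $\cF^+$-measurable. We apply Theorem \ref{thm:led} on the one-sided factor defined by $\cF^+$, and find that $\fm^+\triangleq\mathbf{Q}[\fm\,|\,\cF^+]$ also satisfies \eqref{eq:equiv}. Hence
\[
\mathbf{Q}[\fm\,|\,\omega,y_k:k\ge-n]=(\gamma_{-n})_*\big(\fm^+\circ\hat T^{-n}\big)=\fm^+\qquad\forall n\ge0 .
\]
By martingale convergence and Lemma \ref{lem:code}, $\fm=\fm^+$. The same argument for $\hat T^{-1}$, whose cocycle $\gamma_{-1}^{-1}$ is $\cF^-$-measurable, shows that $\fm$ is $\cF^-$-measurable.

Extend $\fm$ to all collisions in the components of $\mathfrak{C}$ by $\fm_{\gamma\zeta}\triangleq\gamma_*\fm_\zeta$, and put $\fm=0$ elsewhere. Then \eqref{eq:equiv} says that $\fm_{(\omega,Tz)}=\fm_{(\omega,z)}$. For fixed $\omega$, the measure $\fm$ is thus a function of $(y_k)_{k\ge1}$ as well as of $(y_k)_{k\le0}$. We apply Lemma \ref{lem:key1} to $\int\psi\,d\fm$ for $\psi$ in a countable dense subset of $C(\partial M)$. It follows that $\fm$ takes a constant value $\fm_\cC$ on each $\cC\in\mathfrak{C}$. This contradicts Lemma \ref{lem:key2}.
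\end{proof}

\subsection{Proof of Theorems \ref{thm:speed} and \ref{thm:erg}}

For $R>0$, let $\omega_R$ be obtained from $\omega$ by deleting all centres in $B(o,R+r)$. Then
\begin{equation}\label{eq:del}
D(\omega_R)\supseteq D(\omega)\cup B(o,R),\qquad\mathrm{Law}(\omega_R)\ll\bP .
\end{equation}

\begin{prop}\label{prop:erg}
If $p_\infty(\lambda)>0$, then $\hat T$ is ergodic on $Y_\infty$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:code}, it suffices to consider the forward Birkhoff limit $\bar g$ of a bounded function $g$ of $\omega\cap B(o,k)$ and $y_{-k},\dots,y_k$. By Lemma \ref{lem:hopf}, $\bar g$ is constant on each component. Suppose that, with positive probability, it takes different values on two unbounded components $\cC_1,\cC_2$. We may assume that both meet a fixed ball $B(o,R)$.

By Proposition \ref{prop:pos}, for each $R'$ there is a set of collisions in $\cC_i$, of positive measure, whose forward trajectories never enter $B(o,R')$. If $R'$ is large, replacing $\omega$ by $\omega_R$ changes neither these forward trajectories nor the values of $g\circ T^n$ along them for $n\ge k$. But $\cC_1$ and $\cC_2$ lie in one component of $D(\omega_R)$, on which $\bar g$ is then not constant. In view of \eqref{eq:del}, this contradicts Lemma \ref{lem:hopf}.

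Thus $\bar g$ has the same value on all unbounded components. This value is a $\Gamma$-invariant function of $\omega$, and it is deterministic because the Poisson process is mixing under $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
Let $\mathbf{Q}_\infty\triangleq\mathbf{Q}(\,\cdot\,|Y_\infty)$. By Propositions \ref{prop:pos} and \ref{prop:erg}, on $Y_\infty$ the function $\mathsf{s}$ is a positive constant and $t_n/n\to\mathbf{Q}_\infty[\tau]$. Since $t_{n+1}/t_n\to1$, we get $\rho(X_0,X_t)/t\to\ell\triangleq\mathsf{s}/\mathbf{Q}_\infty[\tau]>0$. A transversal reflection changes the velocity, so
\[
\mathsf{s}\le\tfrac12\mathbf{Q}_\infty[\rho(p_0,p_2)]<\mathbf{Q}_\infty[\tau],
\]
and $\ell<1$. Finally, the angular speed of $X_t$ seen from $o$ is at most $1/\sinh\rho(o,X_t)$. This is integrable at infinity, so $X_t$ converges in $M\cup\partial M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
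The collisions of a bounded component have finite measure. The proof of Lemma \ref{lem:hopf} therefore applies to $T$ on that component with $\omega$ fixed, which gives (a). For (b), apply Birkhoff's theorem on $Y_\infty$ to $\int_0^\tau f(\omega,\Phi_sz)ds$ and to $\tau$. The ratio of their means is the stated conditional expectation, by \eqref{eq:stat} and isometry invariance.
\end{proof}

\section{Local ergodicity}\label{sec:local}

This section is devoted to Lemma \ref{lem:key1}. We put $m\triangleq d-1$. Statements are formulated for the past; their counterparts for the future follow by time reversal.

\subsection{Some estimates on Jacobi fields}

A variation of a regular trajectory is described by the component $J(t)$ of the variation field orthogonal to the velocity. We recall the standard rules (see \cite{SC87,Wo94}). During a flight, $J''=J$. At a collision,
\[
J_+=\mathsf{R}J_-,\qquad J'_+=\mathsf{R}J'_-+\Theta J_+,
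\]
where $\mathsf{R}$ is the reflection and $\Theta$ is symmetric and nonnegative. The variations of the collision point and of the collision time have size at most $|J|/\cos\varphi$. The symplectic form $\Omega(I,J)\triangleq\langle I,J'\rangle-\langle I',J\rangle$ is constant in time.

\begin{lem}\label{lem:jac}
Consider a trajectory which is regular on $[-s,0]$, and Jacobi fields $J$ with $J(-s)=0$.
\begin{itemize}
\item[(i)] One has $|J(t)|\le e^{t}|J(0)|$ for $t\in[-s,0]$. In particular, $J'(0)=\mathsf{B}_sJ(0)$ for a symmetric operator $\mathsf{B}_s$.
\item[(ii)] If $\sigma\le s$ and $[-\sigma,0]$ contains no collision time, then $|J-J'|\le e^{-2\sigma}|J+J'|$ at time $0$.
\item[(iii)] If $2\le s\le s'$ and the trajectory is regular on $[-s',0]$, then $\|\mathsf{B}_s-\mathsf{B}_{s'}\|\le Ce^{-2s}$ with a universal constant $C$.
\end{itemize}
\end{lem}

\begin{proof}
The quantity $\langle J,J'\rangle-|J|^2$ vanishes at time $-s$. It has derivative $|J'-J|^2$ during flights and nonnegative jumps at collisions. Hence $\langle J,J'\rangle\ge|J|^2$, which gives (i); the symmetry follows from the conservation of $\Omega$.

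For (ii), note that $|J-J'|\le|J+J'|$ at time $-\sigma$. During a flight the left side decays like $e^{-t}$ and the right side grows like $e^t$.

For (iii), let $I,J$ vanish at $-s,-s'$ respectively, with $|I(0)|=|J(0)|=1$. Since $\langle J,J'\rangle$ is nonnegative and increases at rate at least $|J'|^2$,
\[
\int_{-s}^{-s+1}|J'|^2dt\le\langle J,J'\rangle(-s+1)\le\tfrac12|J(-s+2)|^2\le Ce^{-2s},
\]
and likewise for $I$. Now integrate the constant $\Omega(I,J)=\langle I(0),(\mathsf{B}_{s'}-\mathsf{B}_s)J(0)\rangle$ over $[-s,-s+1]$, and use (i) and the Cauchy--Schwarz inequality.
\end{proof}

We next choose local coordinates. Fix $z_0=(x_0,v_0)\in T^1D$ and $\sigma\in(0,1/2)$ with $B(x_0,5\sigma)\subseteq D$. Let $\Sigma$ be the totally geodesic hyperplane through $x_0$ orthogonal to $v_0$. The unit vectors near $z_0$ that are based in $\Sigma\cap B(x_0,\sigma/2)$ form a cross-section of the flow. Its tangent vectors are identified with Jacobi fields. We take coordinates $z=(a,b)\in\mathbb{R}^m\times\mathbb{R}^m$ on it such that, at $z_0$, the components of $J$ are
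\[
J_a=J(0)-J'(0),\qquad J_b=J(0)+J'(0).
\]
At $z_0$ one then has $2\Omega(I,J)=\langle I_a,J_b\rangle-\langle I_b,J_a\rangle$.

By Lemma \ref{lem:jac}-(ii) and continuity, there are open cubes $U\Subset U'$ around $z_0$ and constants $\kappa\in(0,1)$, $C_1>0$ with the following properties. If $z\in U'$ and $J\ne0$ vanishes at some time before $-4\sigma$, then
\begin{equation}\label{eq:cone}
|J_a|\le\kappa|J_b|,\qquad C_1^{-1}|J_b|\le|J(0)|\le\max_{|t|\le2\sigma}|J(t)|\le C_1|J_b| .
\end{equation}
Moreover, the Euclidean normal $\nu=(\nu_a,\nu_b)$ of the hyperplane $\{I:\Omega(I,J)=0\}$ satisfies
\begin{equation}\label{eq:normal}
|\nu_b|\le\kappa|\nu_a| .
\end{equation}
For fields vanishing in the future, $a$ and $b$ are interchanged. We also take $U'$ so small that the transverse Liouville measure is comparable to Lebesgue measure on it.

By \eqref{eq:cone}, the fields along $z$ that vanish at time $-s\le-2$ form a graph $J_a=K_s(z)J_b$ with $\|K_s(z)\|\le\kappa$. If $x\in U$ has a \emph{regular past}, meaning that it is regular on $(-\infty,0]$, then $K(x)\triangleq\lim_{s\to\infty}K_s(x)$ exists by Lemma \ref{lem:jac}-(iii). For a compact set $F$ of such points, we claim that
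\begin{equation}\label{eq:slope}
\lim_{\eta\downarrow0}\ \sup\big\{\|K_s(z)-K(x)\|:x\in F,\ |z-x|\le\eta,\ s\ge1/\eta\big\}=0,
\end{equation}
where $z$ is required to be regular on $[-s,0]$. Indeed, given $x\in F$, take a large $s_0$ such that $-s_0$ is not a collision time of $x$. Then $K_{s_0}$ is continuous near $x$, and $\|K_s-K_{s_0}\|=O(e^{-2s_0})$ for $s\ge s_0$. The claim follows by compactness.

\begin{lem}\label{lem:sing}
There is a countable family of smooth hypersurfaces in $U'$ with the following property. Each $z\in U'$ whose past is not regular lies on one of them whose normal at $z$ satisfies \eqref{eq:normal}.
\end{lem}

\begin{proof}
By Lemma \ref{lem:acc}, the backward trajectory reaches a first tangency or corner $p$ at a time $-s$, after finitely many reflections. For each finite itinerary, these reflections define a local diffeomorphism from an open subset of $U'$ to the space of oriented geodesics.

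In that space, the geodesics tangent to $S_y$ form a smooth hypersurface. So do the geodesics leaving $O_y$ transversally through $S_y\cap S_{y'}$, because the exit point is a submersion onto $S_y$. We take the preimages of all these hypersurfaces.

Let $e$ be a unit vector at $p$ orthogonal to the velocity, and also orthogonal to $S_y$ in the first case and to $S_y\cap S_{y'}$ in the second. Every field $I$ tangent to the hypersurface satisfies $\langle I(-s),e\rangle=0$. This says that $\Omega(I,J)=0$ for the field with $J(-s)=0$ and $J'(-s)=e$, so \eqref{eq:normal} applies.
\end{proof}

\subsection{An averaged estimate on singularities}

Put $h_y(x)\triangleq\rho(x,y)-r$, and let $h_1(x)\le h_2(x)$ be the two smallest of the numbers $h_y(x)$, $y\in\omega$. For a unit vector at $x$, let $|\dot h_1|$ be the absolute value of the derivative of $h_y$ in its direction, where $y$ is a nearest centre; in case of a tie, take the smallest value. A unit vector based in $\overline D$ is called \emph{$\eps$-singular} if
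\[
h_2\le\eps\qquad\text{or}\qquad\max\{h_1,|\dot h_1|\}\le\eps .
\]
We need to detect, from one trajectory, whether some nearby trajectory becomes $\eps$-singular. Set $A_0\triangleq3+\coth r$ and $A\triangleq12A_0$. For $0<\eps\le A^{-2}$ define
\[
\theta\triangleq\max\{\eps,\min\{h_2,\sqrt\eps\}\},\qquad
g_\eps\triangleq\frac1\theta\,\mathbf{1}\Big\{h_1\le A\eps,\ |\dot h_1|\le\frac{A\eps}{\theta}\Big\}.
\]

\begin{lem}\label{lem:detect}
(i) For every fixed $(x,v)\in T^1M$, one has $\bE[g_\eps(x,v);x\in D]\le C\eps$ with $C=C(d,r,\lambda)$.

(ii) Let $X,X'$ be regular trajectories on $[t,t+\sqrt\eps]$ with $\rho(X_s,X'_s)\le\eps$ throughout. If $X'$ is $\eps$-singular at time $t$, then
\[
\int_t^{t+\sqrt\eps}g_\eps(X_s,V_s)\,ds\ge\frac1A .
\]
\end{lem}

\begin{proof}
(i) Given $h_1$ and $h_2$, the direction of the nearest centre is uniform. The condition on $\dot h_1$ therefore has conditional probability at most $C\eps/\theta$. Also $\bP(0<h_1\le A\eps)\le C\eps$, and $\bP(0<h_1\le A\eps,\,h_2\in dh)\le C\eps\,dh$ for $h\le1$. The expectation is thus at most
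\[
C\eps\,\bE[\theta^{-2};0<h_1\le A\eps]\le C\eps\Big(1+\eps\int_0^{\sqrt\eps}\frac{dh}{\max\{\eps,h\}^2}\Big)\le C\eps .
\]

(ii) Suppose first that $h_2(X'_t)\le10A_0\eps$. For $s\in[t,t+\eps]$ one has $h_1(X_s)\le h_2(X_s)\le A\eps$. Then $\theta\le A\eps$, the condition on $\dot h_1$ is void, and $g_\eps\ge1/(A\eps)$ on this interval.

Otherwise $\theta_0\triangleq\min\{h_2(X'_t),\sqrt\eps\}\ge10A_0\eps$, and the centre $y$ nearest to $X'_t$ satisfies $h_y\le\eps$ and $|\dot h_y|\le\eps$ at time $t$. During $I\triangleq[t,t+\theta_0/2]$, both trajectories stay at distance more than $A_0\eps$ from all other obstacles. During a flight one has $0\le\ddot h_y\le\coth r$, and a reflection on $S_y$ changes $\dot h_y$ from $-\cos\varphi$ to $\cos\varphi$. It follows that $h_y(X'_s)\le(2+\coth r)\eps$ on $I$. Hence $h_y(X_s)\le A_0\eps$ on $I$, and $y$ is the centre nearest to $X_s$.

The function $s\mapsto h_y(X_s)$ is convex on $I$, with values in $[0,A_0\eps]$. On the middle third of $I$, its derivative is therefore at most $6A_0\eps/\theta_0$ in absolute value. Since $\theta(X_s)\le2\theta_0$, we get $g_\eps\ge1/(2\theta_0)$ there. The integral is at least $1/12$.
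\end{proof}

Let $\eps_j\triangleq\delta/j^2$. Consider $z\in U$ whose trajectory is regular on $\mathbb{R}$, with infinitely many collisions in both directions. We call it \emph{$\delta$-safe in the past} if
\begin{equation}\label{eq:safe}
\int_{-j}^{-j+2}g_{\eps_j}(\Phi_sz)\,ds<\frac1A
\end{equation}
for all integers $j\ge2$. Let $\mathcal{N}^-_k(\delta)\subseteq U$ be the set where \eqref{eq:safe} fails for some $j\ge k$. Safety in the future and the sets $\mathcal{N}_k^+(\delta)$ are defined symmetrically.

\begin{lem}\label{lem:tail}
Almost surely, for every chart $U$ as above,
\[
\inf_{k\ge2}\ \liminf_{\delta\downarrow0}\ \frac1\delta\sum_{\pm}\Big(\Leb\big(\mathcal{N}^\pm_2(\delta/k)\big)+\Leb\big(\mathcal{N}^\pm_k(\delta)\big)\Big)=0 .
\]
\end{lem}

\begin{proof}
For $R\in\mathbb{N}$ set
\[
\Lambda_k(\delta)\triangleq\sum_{j\ge k}\int_{T^1(D\cap B(o,R))}\int_{j-2\le|s|\le j+1}g_{\eps_j}(\Phi_sz)\,ds\,\mu(dz).
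\]
Cover $B(o,R)$ by finitely many translates of $\Pi$. By \eqref{eq:stat} and Lemma \ref{lem:detect}-(i), $\bE[\Lambda_k(\delta)]\le C_R\delta/k$. Fatou's lemma along $\delta=1/n$ gives
\[
\bE\Big[\liminf_{\delta}\delta^{-1}\big(\Lambda_2(\delta/k)+\Lambda_k(\delta)\big)\Big]\le\frac{2C_R}{k}.
\]
The infimum over $k$ of these lower limits therefore vanishes almost surely, simultaneously for all $R$. If $B(x_0,5\sigma)\subseteq B(o,R)$, integration over a flow box of length $\sigma$ on $U$ shows that $\Leb(\mathcal{N}_k^\pm(\delta))\le C_U\Lambda_k(\delta)$. The result follows.
\end{proof}

From now on we fix $\omega$ for which Lemma \ref{lem:tail} holds and \eqref{eq:limits} holds almost everywhere. Constants may depend on $\omega$ and on the chart.

\subsection{Construction of leaves}

In place of unstable manifolds we use wave fronts issued from a collision point in the distant past.

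\begin{lem}\label{lem:leaf}
There is $c_1>0$ such that the following holds for all small $\delta$. Let $z=(a,b)\in U$ be $\delta$-safe in the past and let $n\ge1$. Then $U'$ contains a smooth graph through $z$,
\[
\cW_n^-(z)=\{(\alpha(b'),b'):|b'-b|\le c_1\delta\},\qquad\|D\alpha\|\le\kappa,
\]
whose points are regular back to their collision number $-n$, with the same $y_0,\dots,y_{-n}$ and the same $p_{-n}$ as $z$. Moreover, put $s_k\triangleq|t_{-k}(z)|+3$. Above each segment $u\mapsto b+u(b'-b)$, $u\in[0,1]$, one has
\begin{equation}\label{eq:leafbd}
\min\{\cos\varphi_{-k},h_2(p_{-k})\}\ge\frac{\delta}{s_k^2},\qquad|\partial_up_{-k}|\le Cs_k^2e^{-s_k},\qquad0\le k\le n .
\end{equation}
\end{lem}

\begin{proof}
Choose $c_1$ such that $C_1c_1e^{2-j}\le j^{-2}$ for all $j\ge2$. For a unit vector $e$ at $p_{-n}(z)$, let $X^e$ be the trajectory leaving this point at time $t_{-n}(z)$ with velocity $e$. Let $\mathcal{O}$ be the open set of those $e$ for which $X^e$ is regular up to time $0$, hits exactly the obstacles centred at $y_{-n},\dots,y_0$, ends in $B(x_0,\sigma)$, and has a last flight whose geodesic passes through a point $z(e)\in U'$. By \eqref{eq:cone}, $e\mapsto b(z(e))$ is a local diffeomorphism on $\mathcal{O}$.

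Starting from the trajectory $X$ of $z$, lift the segment $b+u(b'-b)$ to a path $e_u$ in $\mathcal{O}$ for as long as possible. These trajectories leave the same point at the same time. Their variation field is therefore orthogonal to the velocity, and is a Jacobi field $J$ vanishing at $t_{-n}(z)$. By \eqref{eq:cone} and Lemma \ref{lem:jac}-(i), and then by integration in $u$,
\begin{equation}\label{eq:close}
|J(t)|\le C_1c_1\delta e^t,\qquad\rho(X^{e_u}_t,X_t)\le C_1c_1\delta e^t,\qquad t_{-n}(z)\le t\le0 .
\end{equation}

Put $j(t)\triangleq\max\{2,\lceil|t|\rceil\}$. We claim that $X^{e_u}$ is not $\eps_{j(t)}$-singular at time $t$. For $t\ge-\sigma$ this is clear, since $X_t^{e_u}\in B(x_0,2\sigma)$. Let $t<-\sigma$ and $j=j(t)$. If $\sqrt\delta\le\sigma$, then $[t,t+\sqrt{\eps_j}]\subseteq[-j,-j+2]$, and on this interval the distance in \eqref{eq:close} is at most $\eps_j$. The claim follows from Lemma \ref{lem:detect}-(ii) and \eqref{eq:safe}.

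Along the lift, the quantities $\cos\varphi$ and $h_2$ are thus bounded below, and so are the lengths of the flights between collisions. A subsequential limit of the $X^{e_u}$ is then a billiard trajectory with transversal reflections on the same obstacles, and it meets no corner. It has no tangency either, since a tangency would violate the claim for nearby $u$. By \eqref{eq:close} and \eqref{eq:cone}, it ends in $B(x_0,\sigma)$ and crosses $\Sigma$ within distance $2c_1\delta$ of $z$. Hence the limit lies in $\mathcal{O}$, and the lift extends to $u=1$. The lifts of all radial segments give a smooth local inverse on the ball, which defines $\alpha$. The bound on $D\alpha$ is \eqref{eq:cone}.

At a collision time $t$ one has $|J(t)|\le\eps_{j(t)}\le\cos\varphi$. Each collision time therefore moves by at most $1$ along the segment. Now \eqref{eq:leafbd} follows from the claim and \eqref{eq:close}.
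\end{proof}

Similarly, a point $z'=(a',b')$ which is $\delta'$-safe in the future has a leaf $\cW_n^+(z')$. It is the graph of a $\kappa$-Lipschitz map $\beta$ on $\{a:|a-a'|\le c_1\delta'\}$, and $y_1,\dots,y_{n+1}$ and $p_{n+1}$ are constant along it. Since $\kappa<1$, two leaves of opposite types meet in at most one point. They do meet if some $w\in\cW_n^-(z)$ satisfies
\begin{equation}\label{eq:meet}
|b(w)-b(z)|+c_1\delta'\le c_1\delta,\qquad|w-z'|\le(1-\kappa)c_1\delta' .
\end{equation}
Indeed, $\beta\circ\alpha$ is then a contraction of the closed ball of radius $c_1\delta'$ around $b(w)$ into itself.

\subsection{A crossing lemma}

Let $f^\pm$ be as in Lemma \ref{lem:key1}. By passing to level sets, we may assume that they are the indicators of Borel sets $\mathcal{E}^\pm\subseteq\omega^{\mathbb{N}}$. Let $E\subseteq U'$ be the set of points whose past itinerary lies in $\mathcal{E}^-$. Itineraries are constant along flights, so $E$ agrees up to a Lebesgue null set with the set of points whose future itinerary lies in $\mathcal{E}^+$.

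\begin{lem}\label{lem:cross}
Let $Z^-,Z^+\subseteq U$ be sets of positive measure, consisting of points that are $\delta$-safe in the past and $\delta'$-safe in the future respectively. Suppose that for each $(z,z')\in Z^-\times Z^+$, the leaves $\cW_n^-(z)$ and $\cW_n^+(z')$ meet for all large $n$. Then one cannot have both $Z^-\subseteq E$ and $Z^+\cap E=\emptyset$.
\end{lem}

\begin{proof}
Suppose that both hold. We pass to subsets of positive measure three times. By inner regularity, we may assume that the past itineraries of $Z^-$ lie in a closed set $\mathcal{K}^-\subseteq\mathcal{E}^-$, and that the future itineraries of $Z^+$ lie in a closed set $\mathcal{K}^+$ disjoint from $\mathcal{E}^+$. By \eqref{eq:limits}, we may assume that $|t_k|/(|k|+1)$ is bounded above and away from zero on $Z^\pm$, uniformly in $k$. Finally, there are $n_0$ and a set $\mathcal{Z}\subseteq Z^-\times Z^+$ of positive measure on which the leaves meet for all $n\ge n_0$. Constants below may depend on these choices and on $\delta,\delta'$, but not on $n$.

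\vspace{2mm}\noindent\emph{Step 1: a formula for the density.} By \eqref{eq:cone}, $(p_{-n},b)$ is a system of local coordinates at each point that is regular back to collision $-n$. Write $da\,db=\Delta_n^-\,dp_{-n}\,db$. To compute $\Delta_n^-$, put $q_k\triangleq p_{-k}$ for $0\le k\le n$, and let $q_{-1}\in\Sigma$ be the base point. Let $\psi_k$ be the angle between the trajectory and the normal at $q_k$, and let $\tau_k\triangleq\rho(q_k,q_{k-1})$. Each $q_k$ varies in its own sphere, or in $\Sigma$.

Let $\mathsf{M}_k$ be the mixed second derivative of $\rho(q_k,q_{k-1})$. Let $\mathsf{H}$ be the Hessian of $\sum_{k=0}^n\tau_k$ with respect to $q_0,\dots,q_{n-1}$; it is block tridiagonal. In orthonormal frames,
\begin{equation}\label{eq:hess}
|\det\mathsf{M}_k|=\frac{\cos\psi_k\cos\psi_{k-1}}{\sinh^m\tau_k},\qquad
\mathsf{H}\ge\mathrm{diag}\big(2\coth r\,\cos\psi_k\cdot\mathrm{Id}\big)_{0\le k<n}.
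\end{equation}
The first relation holds because the mixed derivative of $\rho$ is $-1/\sinh\rho$ times the scalar product of the components orthogonal to the geodesic. The second follows from the convexity of $L$ and \eqref{eq:grad}, since the spheres have principal curvatures $\coth r$.

Up to normalization, the transverse Liouville measure is $|\det\mathsf{M}_n|\,dq_n\,dq_{n-1}$. Differentiating the law of reflection with $q_n$ fixed gives
\[
\partial q_{n-1}/\partial q_{-1}=-(\mathsf{H}^{-1})_{n-1,0}\,\mathsf{M}_0 .
\]
The minor of $\mathsf{H}$ complementary to this corner block is block triangular. Jacobi's identity for minors of the inverse thus gives $|\det(\mathsf{H}^{-1})_{n-1,0}|=\prod_{k=1}^{n-1}|\det\mathsf{M}_k|/\det\mathsf{H}$. By \eqref{eq:cone}, the Jacobian between $q_{-1}$ and $b$ along a leaf is bounded above and below. We obtain the following version of Hill's formula (cf.\ \cite{BT10}):
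\begin{equation}\label{eq:hill}
C^{-1}\Delta_n^-\le\frac{\prod_{k=0}^n|\det\mathsf{M}_k|}{\det\mathsf{H}}\le C\Delta_n^- .
\end{equation}

\vspace{2mm}\noindent\emph{Step 2: bounded distortion.} Let $z\in Z^-$, and move along a radial segment of $\cW_n^-(z)$. Consecutive collisions occur on different spheres, so \eqref{eq:leafbd} gives
\[
\min\{\cos\psi_k,\tau_k\}\ge c(k+1)^{-2},\qquad|\partial_uq_k|\le Ce^{-ck},\qquad 0\le k\le n .
\]
Also $\cos\psi_{-1}\ge c$ and $|\partial_uq_{-1}|\le C$. We differentiate in $u$, using normal coordinates centred at the current points $q_k$. The derivatives of $\rho$ of orders one to three are bounded by $C(1+\rho^{-2})$. Hence $\partial_u\log|\det\mathsf{M}_k|$ and the blocks in row $k$ of $\partial_u\mathsf{H}$ are bounded by $C(k+1)^Ce^{-ck}$. By \eqref{eq:hess},
\[
\|(\mathsf{H}^{-1})_{j,k}\|\le(\cos\psi_j\cos\psi_k)^{-1/2}.
\]
Only blocks with $|j-k|\le1$ enter $\partial_u\log\det\mathsf{H}=\mathrm{tr}(\mathsf{H}^{-1}\partial_u\mathsf{H})$. The logarithmic derivative of the middle term in \eqref{eq:hill} is therefore at most $C\sum_{k\ge0}(k+1)^Ce^{-ck}$ in absolute value. We conclude that
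\begin{equation}\label{eq:dist}
\Delta_n^-(w)\ge c\,\Delta_n^-(z)\qquad\forall z\in Z^-,\ w\in\cW_n^-(z).
\end{equation}
The same holds along the leaves of $Z^+$ for the density $\Delta_n^+$ of Lebesgue measure in the coordinates $(p_{n+1},a)$.

\vspace{2mm}\noindent\emph{Step 3: the measure of the crossing points.} For $(z,z')\in\mathcal{Z}$ and $n\ge n_0$, let $w$ be the intersection point of the two leaves, and set
\[
\Psi(z,z')\triangleq(w,b(z),a(z')).
\]
This map is injective. Indeed, $z$ is recovered by lifting the segment from $b(w)$ to $b(z)$, starting at $w$ and keeping $p_{-n}$ fixed. The point $z'$ is recovered in the same way.

For given itineraries, $(p_{-n},p_{n+1},b(z),a(z'))$ is a system of local coordinates on both the source and the target of $\Psi$, and $\Psi$ preserves these coordinates. In them, Lebesgue measure on the source has density $\Delta^-_n(z)\Delta_n^+(z')$. On the target it has density
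\[
\frac{\Delta_n^-(w)\Delta_n^+(w)}{|\det(\mathrm{Id}-D\alpha\,D\beta)|}\ge2^{-m}\Delta_n^-(w)\Delta_n^+(w),
\]
as one sees by differentiating the equations $a=\alpha(p_{-n},b)$ and $b=\beta(p_{n+1},a)$ for $w$. By \eqref{eq:dist} and the area formula, $\Leb(\Psi(\mathcal{Z}))\ge c\,\Leb(\mathcal{Z})$.

Let $Q_n\subseteq U'$ be the set of points for which $(y_0,\dots,y_{-n})$ begins an element of $\mathcal{K}^-$ and $(y_1,\dots,y_{n+1})$ begins an element of $\mathcal{K}^+$. It contains all the points $w$ above. As the other two coordinates of $\Psi$ are bounded, $\inf_n\Leb(Q_n)>0$. The sets $Q_n$ decrease, so their intersection has positive measure. Since $\mathcal{K}^\pm$ are closed, its points have past itinerary in $\mathcal{E}^-$ and future itinerary outside $\mathcal{E}^+$. This contradicts $f^-=f^+$ a.e.
\end{proof}

\subsection{Proof of Lemma \ref{lem:key1}}

We use three standard facts about a set $E$ of finite perimeter in an open cube $U\subset\mathbb{R}^{2m}$ (see \cite[Chapters 2 and 3]{AFP00}). Here $\mathcal{H}$ is the $(2m-1)$-dimensional Hausdorff measure.
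\begin{itemize}
\item[\bf P-(i)] An $L^1$-limit of sets with uniformly bounded perimeter in $U$ has finite perimeter in $U$.
\item[\bf P-(ii)] If $E$ is neither null nor conull in $U$, its reduced boundary $\partial^*E\subseteq U$ satisfies $0<\mathcal{H}(\partial^*E)<\infty$. At each $x\in\partial^*E$, the sets $(E-x)/\eta$ converge in $L^1_{\mathrm{loc}}$ as $\eta\downarrow0$ to a half-space $\{\langle\nu(x),\cdot\rangle<0\}$, where $|\nu(x)|=1$.
\item[\bf P-(iii)] If $S$ is a smooth hypersurface, then $\nu(x)$ is normal to $S$ for $\mathcal{H}$-a.e.\ $x\in S\cap\partial^*E$.
\end{itemize}
It suffices to show that $E$ is null or conull in $U$. Since $z_0$ was arbitrary, the common value of $f^\pm$ is then locally a.e.\ constant on $T^1D$, and each $T^1\cC$ is connected.

\vspace{2mm}\noindent\emph{Step 1: $E$ has finite perimeter in $U$.} Call a point safe if it is $\delta$-safe in both time directions. By Lemma \ref{lem:tail}, there is a sequence $\delta\downarrow0$ along which the remaining points have measure at most $C\delta$.

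Divide $U$ into congruent cubes with side comparable to $\delta$ and diameter at most $(1-\kappa)c_1\delta/2$. Call a cube good if its safe points have positive measure. At most $C\delta^{1-2m}$ cubes are not good. Apply \eqref{eq:meet} with $w=z$ and $\delta'=\delta$. By Lemma \ref{lem:cross}, the safe points of a good cube lie almost all in $E$ or almost all outside $E$, and adjacent good cubes are of the same kind.

Let $E_\delta$ be the union of the good cubes of the first kind. It differs from $E\cap U$ by a set of measure at most $C\delta$. Every face of its boundary in $U$ belongs to a cube which is not good, so its perimeter is at most $C\delta^{1-2m}\cdot\delta^{2m-1}=C$. Now apply {\bf P-(i)}.

\vspace{2mm}\noindent\emph{Step 2: a part of the boundary that is transversal to the leaves.} Suppose that $E$ is neither null nor conull in $U$. Reversing time if necessary, we may assume that $|\nu_b|\ge|\nu_a|$ on a subset of $\partial^*E$ of positive $\mathcal{H}$-measure. This inequality is incompatible with \eqref{eq:normal}. By Lemma \ref{lem:sing} and {\bf P-(iii)}, almost every point of this subset therefore has a regular past. By Egorov's theorem there is a compact set $F$ of such points, with $\mathcal{H}(F)>0$, on which the convergence in {\bf P-(ii)} is uniform.

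For $x\in F$, put $e_x\triangleq(K(x)\nu_b,\nu_b)$ with $\nu=\nu(x)$. Then $|e_x|\le2$ and
\[
\langle\nu,e_x\rangle\ge|\nu_b|^2-\kappa|\nu_a||\nu_b|\ge\frac{1-\kappa}{2}.
\]
Let $\eta\triangleq c_1\delta/4$, and let $B_x^\pm$ be the Euclidean balls with centres $x\pm\eta e_x$ and radius $(1-\kappa)\eta/4$. They lie within distance $3\eta$ of $x$, on opposite sides of the tangent hyperplane. Hence, uniformly in $x\in F$,
\begin{equation}\label{eq:sides}
\Leb(B_x^-\setminus E)+\Leb(B_x^+\cap E)=o(\delta^{2m})\qquad\text{as }\delta\downarrow0 .
\end{equation}
Let $\{x_i\}$ be a maximal $6\eta$-separated subset of $F$. Since $\mathcal{H}(F)>0$, it has at least $c\,\delta^{1-2m}$ elements. The balls $B^\pm_{x_i}$ are disjoint, and
\begin{equation}\label{eq:total}
\sum_i\Leb(B^-_{x_i})\ge c_2\delta
\end{equation}
for a constant $c_2>0$ and all small $\delta$.

\vspace{2mm}\noindent\emph{Step 3: some leaves cross this part of the boundary.} By Lemma \ref{lem:tail}, we can fix $k\ge2$ and a sequence $\delta\downarrow0$ along which
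\begin{equation}\label{eq:few}
\Leb\big(\mathcal{N}_k^-(\delta)\big)+\Leb\big(\mathcal{N}_2^+(\delta/k)\big)\le\frac{c_2\delta}{2}.
\end{equation}
The conditions \eqref{eq:safe} with $j<k$ hold automatically near $F$. Indeed, by compactness there is $\eps_*>0$ such that the trajectories from a neighborhood of $F$ are regular and never $\eps_*$-singular during $[-k,0]$. At a vector which is not $\eps_*$-singular, $g_\eps=0$ as soon as $A\sqrt\eps\le\eps_*$.

Combining this with \eqref{eq:sides}--\eqref{eq:few}, for small $\delta$ in our sequence we find $x=x_i$ and a set $Z^-\subseteq B_x^-$ of positive measure with two properties:
\begin{itemize}
\item the points of $Z^-$ lie in $E$ and are $\delta$-safe in the past;
\item the points of $Z^+\triangleq Z^-+2\eta e_x$ lie outside $E$ and are $(\delta/k)$-safe in the future.
\end{itemize}
After shrinking $Z^-$, we may assume that its diameter is at most $\delta^2$.

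Let $z\in Z^-$ and $z'\in Z^+$. The leaf $\cW_n^-(z)$ lies within distance $O(\delta)$ of $x$. By \eqref{eq:slope}, for all large $n$ its slope is everywhere $K(x)+o(1)$, with an error that is uniform as $\delta\downarrow0$. The point $w\in\cW_n^-(z)$ with $b(w)=b(z)+2\eta\nu_b$ therefore satisfies
\[
w=z+2\eta e_x+o(\delta)=z'+o(\delta).
\]
Since $k\ge2$ is fixed and $2\eta=c_1\delta/2$, condition \eqref{eq:meet} holds with $\delta'=\delta/k$ when $\delta$ is small. Thus $\cW_n^-(z)$ meets $\cW_n^+(z')$ for all large $n$. This contradicts Lemma \ref{lem:cross}, and Lemma \ref{lem:key1} is proved.

\section{Vacant components and the ideal boundary}\label{sec:boundary}

We finally prove Lemma \ref{lem:key2}. The argument adapts known methods for invariant percolation: the counting of Burton and Keane \cite{BK89}, the relation between amenability and the number of ends \cite{Ad90,BLPS99}, and the exclusion of isolated ends \cite{LS99}.

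\subsection{A graph on the vacant set}

Fix $R_0>\operatorname{diam}\Pi$. A \emph{cell} is a pair $u$ consisting of an element $\gamma\in\Gamma$ and a component of $D\cap B(\gamma o,R_0)$. Its location is $x_u\triangleq\gamma o$. Two cells are adjacent if their sets intersect. The components of the resulting graph correspond to those of $D$, and the infinite ones correspond to the unbounded ones. We use the same name for corresponding components.

In the Poincar\'e model, hyperbolic spheres are Euclidean spheres. By Milnor's bound \cite{Mi64}, the complement of $n$ spheres in $\mathbb{R}^d$ has a number of components that is at most polynomial in $n$. Hence the graph is locally finite, and
\begin{equation}\label{eq:deg}
\bE\sum_{u:x_u=o}(1+\deg u)<\infty .
\end{equation}
The mass transport principle on $\Gamma$ states that, for a $\Gamma$-equivariant function $f\ge0$ of two cells,
\begin{equation}\label{eq:mtp}
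\bE\sum_{u:x_u=o}\sum_vf(u,v)=\bE\sum_{u:x_u=o}\sum_vf(v,u).
\end{equation}
Here $f$ may depend on $\omega$ and on additional invariant randomness.

A \emph{fork} is a finite connected set of cells whose removal from its component leaves at least three infinite pieces. If the removal of some finite set leaves three infinite pieces, then any finite connected set containing it is a fork.

\begin{lem}\label{lem:fork1}
Almost surely the following holds. If a component $\cC$ contains a fork and $W\subset\cC$ is finite, then every infinite piece of $\cC\setminus W$ contains a fork.
\end{lem}

\begin{proof}
Fix $k$, and mark the cells that belong to a fork of size at most $k$. In a component with marked cells, let each cell divide a unit mass equally among the marked cells nearest to it in the graph. By \eqref{eq:deg} and \eqref{eq:mtp}, almost surely no cell receives infinite mass.

Suppose that $\cC$ has marked cells and that an infinite piece $H$ of $\cC\setminus W$ contains no fork. The marked cells in $H$ are then within distance $k$ of $W$. A marked cell outside $H$ that receives mass from $H$ is a nearest marked cell for some element of $W$. Thus all the mass of $H$ goes to a finite set, which is impossible.
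\end{proof}

\begin{lem}\label{lem:fork2}
In the setting of Lemma \ref{lem:key2}, almost surely no component in $\mathfrak{C}$ contains a fork.
\end{lem}

\begin{proof}
We first use the measures $\fm_\cC$ to cut these components into finite classes with small boundary. Let $\chi\ge0$ be a compactly supported Lipschitz function on $M$ with $\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}\cdot)=1$. Let $c_{x,\xi}$ be the unit-speed ray from $x$ to $\xi\in\partial M$. For a cell $u$ of $\cC\in\mathfrak{C}$, define a probability measure on $\Gamma$ by
\[
\pi_u^n(\gamma)\triangleq\frac1n\int_{\partial M}\int_0^n\chi\big(\gamma^{-1}c_{x_u,\xi}(s)\big)\,ds\,\fm_\cC(d\xi).
\]
If $u,v$ are adjacent, the rays $c_{x_u,\xi}$ and $c_{x_v,\xi}$ approach each other exponentially after a time shift of at most $2R_0$. Therefore $\|\pi_u^n-\pi_v^n\|_1\le C/n$.

Take independent standard exponential variables $(e_\gamma)_{\gamma\in\Gamma}$, and let $u$ choose the $\gamma$ minimizing $e_\gamma/\pi_u^n(\gamma)$. This is a standard coupling (see \cite{AS19}). Given $\omega$, the cells $u$ and $v$ both choose $\gamma$ with probability at least
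\[
\frac{\min\{\pi_u^n(\gamma),\pi_v^n(\gamma)\}}{\sum_{\gamma'}\max\{\pi_u^n(\gamma'),\pi_v^n(\gamma')\}} .
\]
Summing over $\gamma$, we see that their choices differ with probability at most $\|\pi_u^n-\pi_v^n\|_1\le C/n$. A \emph{class} consists of all cells of one component that make the same choice. Classes are finite, since $u$ can choose $\gamma$ only if $\rho(x_u,\gamma o)\le n+C$.

Suppose that, with positive probability, a component in $\mathfrak{C}$ contains a fork of size at most $k$. Give all such forks independent uniform labels, and select those whose label is smaller than that of every other such fork they meet. The selected forks are disjoint, and they exist with positive probability.

We claim that the number of selected forks contained in a class is at most the number of edges leaving it. Contract these forks to vertices, take a spanning tree of the contracted component, and keep only its bi-infinite paths. In the remaining tree every vertex has degree at least two, and every contracted fork has degree at least three. A finite set of vertices in a tree spans no more edges than it has vertices. Summing the degrees over the class proves the claim.

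Let $f_1(u)$ indicate that $u$ lies in a selected fork contained in a single class. Let $f_2(u)$ be the number of neighbors of $u$ in other classes. Set both to zero outside $\mathfrak{C}$. By the claim, the average of $f_1$ over any class is at most $k$ times that of $f_2$. By \eqref{eq:mtp}, replacing a function by its class average does not change its expected sum over the cells located at $o$. Hence
\[
\bE\sum_{u:x_u=o}f_1(u)\le k\,\bE\sum_{u:x_u=o}f_2(u)\le\frac{Ck}{n}\,\bE\sum_{u:x_u=o}\deg u .
\]
The right side tends to zero by \eqref{eq:deg}. The left side has a positive limit, because a given selected fork is split with probability at most $Ck/n$. This is a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem:key2}}

Suppose first that $\mathfrak{C}$ is finite and nonempty with positive probability. Average $\fm_\cC$ over $\cC\in\mathfrak{C}$ and take the expectation conditionally on this event. The result is a $\Gamma$-invariant probability measure on $\partial M$. No such measure exists: it would be carried by the two fixed points of each loxodromic element of $\Gamma$, and $\Gamma$ has two such elements with no common fixed point.

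Suppose next that $\mathfrak{C}$ is infinite with positive probability. For some $R$, with positive probability, three components $\cC_1,\cC_2,\cC_3\in\mathfrak{C}$ meet $B(o,R)$. By \eqref{eq:del}, they lie in a single component $\cC'$ of $D(\omega_R)$, and Lemma \ref{lem:fork1} applies to $\omega_R$.

The graphs of $\omega$ and $\omega_R$ agree on the cells located outside a large ball. Let $W$ be a finite connected set of cells of $\cC'$ containing all its cells located in that ball. Each $\cC_i$ contains an infinite piece $H_i$ of $\cC'\setminus W$, so $W$ is a fork. By Lemma \ref{lem:fork1}, $H_1$ contains a fork $W_1$. At least two infinite pieces of $\cC'\setminus W_1$ avoid the connected set $W$, and hence lie in $H_1$. One of these pieces contains a further fork $W_2$, whose removal leaves at least two infinite pieces inside it.

Thus $H_1\setminus(W_1\cup W_2)$ has at least three infinite pieces. In the graph of $\omega$, the set $H_1$ is a piece of $\cC_1$ minus a finite set. Hence $\cC_1$ contains a fork, contrary to Lemma \ref{lem:fork2}. This proves Lemma \ref{lem:key2}, and with it Theorems \ref{thm:speed} and \ref{thm:erg}.

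\end{document}
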